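\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\MM}{\mathbb M}
\newcommand{\GG}{\mathbb G}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\Ne}{\nabla_{\!\varepsilon}}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{Example}[Pro]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Bernstein problem in the roto-translation group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all entire minimizers of the sub-Riemannian perimeter in the roto-translation group $SE(2)=\R^2\times\Sp^1$, with no assumption of regularity, growth or graphicality. The non-trivial ones are the products of a half-plane with $\Sp^1$. The analogous statement holds in $\R^3\times\Sp^2$. In the universal cover of $SE(2)$ the minimizers form an explicit three-parameter family, whose generic member has a boundary of class $C^{1,1}$ but not $C^2$. The results extend to all left-invariant Riemannian metrics on these two groups.
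\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}\label{S:intro}

Bernstein's theorem says that an entire minimal graph in $\R^3$ is a plane. In its measure-theoretic form, the Bernstein problem asks for all sets which minimize perimeter under compactly supported perturbations. In $\R^N$ the non-trivial ones are half-spaces when $N\le 7$, and there are others when $N\ge 8$, see \cite{Si}, \cite{BDG}.

In sub-Riemannian geometry the problem has mostly been studied in the Heisenberg group $\mathbb H^1$. Complete stable surfaces have been classified there under a priori regularity hypotheses \cite{BSV}, \cite{DGNP}, \cite{HRR}, \cite{GR}. These hypotheses are real restrictions, since $\mathbb H^1$ contains large families of entire minimizers of low regularity \cite{CHY}, \cite{Ri}.

This paper concerns the group $SE(2)=\R^2\times\Sp^1$ of rigid motions of the plane, known as the \emph{roto-translation group}. Put $n(\theta)=(\cos\theta,\sin\theta)$ and $n^\perp(\theta)=(-\sin\theta,\cos\theta)$. The left-invariant fields
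\begin{equation}\label{XYT}
X=n\cdot\nabla_x,\qquad Y=\p_\theta,\qquad T=n^\perp\cdot\nabla_x
\end{equation}
satisfy $[Y,X]=T$, $[T,Y]=X$ and $[X,T]=0$. The sub-Riemannian structure is the one for which $X,Y$ is an orthonormal horizontal frame. In the model of the visual cortex of Citti and Sarti \cite{CS}, an occluded image is completed by a minimal surface of this geometry. Hladky and Pauls \cite{HP} described the ruled structure of smooth minimal surfaces, and Galli \cite{Ga} studied complete stationary and stable surfaces of class $C^2$. The natural class for the variational problem is that of sets of locally finite perimeter. In that class the following question has, to our knowledge, remained open.

\medskip
\noindent\textbf{Problem:} \emph{Determine the entire perimeter minimizers in $SE(2)$ and in its universal cover.}
\medskip

We solve it in a slightly wider setting. Throughout the paper $M=\R^d\times\Theta$ denotes one of the spaces
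\[
\MM_2=\R^2\times\Sp^1=SE(2),\qquad \MM_3=\R^3\times\Sp^2,\qquad \GG=\R^2\times\R=\widetilde{SE}(2),
\]
with the product measure. Points are written $(x,\theta)$. The orientation $n=n(\theta)\in\Sp^{d-1}$ is as above when $d=2$, and $n=\theta$ when $d=3$. We fix $\e\in[0,1]$ and set
\begin{equation}\label{grad}
A(\theta)=n\otimes n+\e\,(I-n\otimes n),\qquad \Ne f=\big(A(\theta)\nabla_xf,\ \nabla_\Theta f\big).
\end{equation}
The case of main interest is the sub-Riemannian one, $\e=0$. When $d=2$,
\[
|\Ne f|^2=(Xf)^2+(Yf)^2+\e^2(Tf)^2,
\]
and the values $0<\e\le1$ give all left-invariant Riemannian metrics up to isometry and scaling \cite{Mi}. Total variation on $\MM_2$ and $\MM_3$ is used in image processing \cite{DSPS}.

We write $f\in BV_{loc}$ if $f\in L^1_{loc}(M)$ and the distribution $\Ne f$ is a Radon measure, which we denote by $Df$. A set $E$ has locally finite perimeter if $\chi_E\in BV_{loc}$. We then write
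\[
D\chi_E=\nu_E\,\mu_E,\qquad \mu_E=|D\chi_E|,\qquad P(E;\Om)=\mu_E(\Om).
\]
The unit vector $\nu_E$ is the inner normal, horizontal when $\e=0$. Sets which differ by a null set are identified, and $\varnothing$ and $M$ are called trivial.

\begin{Def}
A set $E\subset M$ of locally finite perimeter is an \emph{entire minimizer} if $P(E;\Om)\le P(F;\Om)$ whenever $\Om$ is open and bounded and $E\triangle F\Subset\Om$.
\end{Def}

Our first result says that the normal of an entire minimizer does not depend on the position $x$.

\begin{MThm}\label{A}
A set $E\subset M$ of locally finite perimeter is an entire minimizer if and only if there are a Borel map $a:\Theta\to\R^d$ and a constant $b$, with $|a|^2+b^2\le1$ and with $b=0$ when $M=\MM_d$, such that
\begin{equation}\label{rep}
\nu_E(x,\theta)=(a(\theta),b)\qquad\text{for $\mu_E$-a.e. }(x,\theta).
\end{equation}
\end{MThm}

Equation \eqref{rep} can be integrated, and this gives the main theorem.

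\begin{MThm}[\textbf{of Bernstein type}]\label{B}
Let $d\in\{2,3\}$ and $\e\in[0,1]$. The non-trivial entire minimizers in $\MM_d$ are exactly the sets
\[
\{(x,\theta)\mid \ip{x}{\xi}>c\},\qquad \xi\in\Sp^{d-1},\ c\in\R .
\]
\end{MThm}

In the universal cover there is one more parameter. For $\xi\in\Sp^1$ let
\begin{equation}\label{S}
S_\xi(\theta)=\int_0^\theta|A(s)\xi|\,ds=\int_0^\theta\sqrt{\ip{\xi}{n(s)}^2+\e^2\ip{\xi}{n^\perp(s)}^2}\ ds .
\end{equation}

\begin{MThm}\label{C}
Let $\e\in[0,1]$. The non-trivial entire minimizers in $\GG$ are exactly the sets
\begin{equation}\label{H}
\{(x,\theta)\mid k\ip{x}{\xi}+b\,S_\xi(\theta)>c\},
\end{equation}
where $\xi\in\Sp^1$, $c\in\R$, $k\ge0$ and $k^2+b^2=1$.
\end{MThm}

When $\e=0$ and $kb\ne0$, the boundary of \eqref{H} is of class $C^{1,1}$ and not $C^2$. Thus a classification within the class $C^2$ misses almost all minimizers of $\GG$. On the other hand, in contrast with $\mathbb H^1$, the family of all minimizers is finite-dimensional.

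Theorem \ref{C} also settles the non-parametric problem. The area of the graph $x_1=u(x_2,\theta)$ over an open set $U$ of the $(y,\theta)$-plane is
\begin{equation}\label{area}
\mathcal A(u;U)=\int_U\sqrt{(\cos\theta-u_y\sin\theta)^2+\e^2(\sin\theta+u_y\cos\theta)^2+u_\theta^2}\ dy\,d\theta .
\end{equation}
We call $u\in W^{1,1}_{loc}(\R^2)$ \emph{stationary} if $\frac{d}{dt}\big|_{t=0^+}\mathcal A(u+t\ph;U)\ge0$ for all bounded $U$ and all $\ph\in C_c^\infty(U)$. For $\e>0$ this is the weak form of the minimal surface equation.

\begin{MThm}\label{D}
A function $u\in W^{1,1}_{loc}(\R^2)$ is stationary if and only if there are $\alpha,\beta,c\in\R$ such that
\[
u(y,\theta)=\alpha y+\beta\int_0^\theta\sqrt{(\cos s-\alpha\sin s)^2+\e^2(\sin s+\alpha\cos s)^2}\ ds+c .
\]
\end{MThm}

The proofs combine two known ideas. The first is that a minimizer has a measurable calibration, by the Hahn--Banach theorem; see Federer \cite{Fe}, and \cite{CGN} for calibrations in periodic media. The second is that, under quadratic growth, a translation can be cut off at arbitrarily small cost. This device comes from statistical mechanics \cite{FP}, and was used to prove monotonicity of minimizers by Savin and Valdinoci \cite{SV}. For local functionals it is usually followed by regularity theory and a strong maximum principle. When $\e>0$ these tools are available, and one could also argue with bounded Jacobi fields as in \cite{MPR}. When $\e=0$ the equation is degenerate and we cannot rely on them. We show instead that \emph{every calibration of a minimizer calibrates all of its translates}. The set of calibrations is then invariant under $\R^d$, and averaging produces one which depends only on $\theta$.

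The closest earlier work is \cite[Section 10]{Ga}. It finds that the complete stationary $C^2$ surfaces of $SE(2)$ with characteristic points are the planes $\{\ip{x}{\xi}=c\}$ and the right-handed helicoids, and it lists the helicoids as the only stable ones among them. Our conclusions disagree with this last assertion. The planes are minimizing (Example \ref{E:planes}), while the helicoid has a smooth compactly supported variation with negative second derivative of area (Example \ref{E:helicoid}). Both facts are short computations, and no result of \cite{Ga} is used below. We do not classify stable sets which are not minimizing, and our method does not reach $\R^d\times\Sp^{d-1}$ for $d\ge4$.

\section{\textbf{Perimeter and calibrations}}\label{S:prelim}

We regard $\Ne f$ as the vector $(Z_1f,\dots,Z_\ell f)\in\R^\ell$. Here $Z_i=(Ae_i)\cdot\nabla_x$ for $i\le d$. The remaining fields are $Y$ when $d=2$, and the three standard rotation fields of $\Sp^2$ when $d=3$. All the $Z_i$ are divergence free and commute with translations in $x$. We write $Df=(D'f,D''f)$, where $D'f$ consists of the first $d$ components. In both dimensions we put $X=n\cdot\nabla_x=\sum_{i\le d}n_iZ_i$. Integrals with no measure indicated are taken with respect to the volume of $M$.

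We need two standard facts about $f\in BV_{loc}$ and a bounded open set $\Om$.
\begin{itemize}
\item[(P1)] There are $f_j\in C^\infty(\Om)$ such that $f_j\to f$ in $L^1_{loc}(\Om)$ and $\int\zeta|\Ne f_j|\to\int\zeta\,d|Df|$ for all $\zeta\in C_c(\Om)$.
\item[(P2)] $\int_\R P(\{f>s\};\Om)\,ds\le|Df|(\Om)$.
\end{itemize}
The first is the Meyers--Serrin theorem \cite[Section 2]{AGM}, see also \cite{FSS}, \cite{GN}. The second follows from the classical coarea formula for the $f_j$, lower semicontinuity of the perimeter, and Fatou's lemma. If $E$ is an entire minimizer, applying (P2) to the levels $0<s<1$ gives
\begin{equation}\label{lg}
\mu_E(\Om)\le|Df|(\Om)\quad\text{whenever $f=\chi_E$ outside a compact subset of $\Om$.}
\end{equation}

\begin{Def}
A field $\sigma\in L^\infty(M;\R^\ell)$ is \emph{admissible} if $|\sigma|\le1$ a.e.\ and $\int\sigma\cdot\Ne\zeta=0$ for all $\zeta\in C_c^\infty(M)$. The \emph{defect} of a set $F$ of locally finite perimeter with respect to $\sigma$ is the distribution
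\[
\cD_\sigma F(\zeta)=\int\zeta\,d\mu_F+\int_F\sigma\cdot\Ne\zeta .
\]
An admissible $\sigma$ \emph{calibrates} $F$ if $\cD_\sigma F=0$.
\end{Def}

Up to sign, the last integral is the pairing of Anzellotti \cite{An}. Note that the restriction of $\cD_\sigma F$ to an open set depends only on the part of $F$ in that set.

\begin{Lem}\label{L:defect}
If $\sigma$ is admissible, then $\cD_\sigma F$ is a non-negative Radon measure. If $\sigma$ calibrates $E$ and $E\triangle F\Subset\Om$, with $\Om$ open and bounded, then
\begin{equation}\label{excess}
\cD_\sigma F(M)=P(F;\Om)-P(E;\Om).
\end{equation}
In particular, a calibrated set is an entire minimizer.
\end{Lem}

\begin{proof}
Let $\zeta\ge0$, and approximate $\chi_F$ near the support of $\zeta$ as in (P1). Testing $\sigma$ with $\zeta f_j$ gives
\[
\int\zeta|\Ne f_j|+\int f_j\,\sigma\cdot\Ne\zeta=\int\zeta\big(|\Ne f_j|-\sigma\cdot\Ne f_j\big)\ge0,
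\]
and the left-hand side tends to $\cD_\sigma F(\zeta)$. Now let $K\subset\Om$ be a compact set containing $E\triangle F$. Outside $K$ we have $\mu_F=\mu_E$ and $\cD_\sigma F=\cD_\sigma E=0$. Evaluating $\cD_\sigma F-\cD_\sigma E$ on a function $\zeta\in C_c^\infty(\Om)$ equal to $1$ near $K$, we obtain \eqref{excess}.
\end{proof}

For fields which depend only on $\theta$, being a calibration is a pointwise condition.

\begin{Lem}\label{L:point}
If $a:\Theta\to\R^d$ is bounded and Borel, $f\in BV_{loc}$ and $\zeta\in C_c^\infty(M)$, then
\begin{equation}\label{parts}
\int\zeta\,a(\theta)\cdot dD'f=-\int f\,a(\theta)\cdot A\nabla_x\zeta .
\end{equation}
Suppose moreover that $b$ is constant and $|a|^2+|b|^2\le1$ everywhere. Then $\sigma=(a(\theta),b)$ is admissible, and it calibrates $E$ if and only if $\nu_E=\sigma$ holds $\mu_E$-a.e.
\end{Lem}

\begin{proof}
For smooth $a$, formula \eqref{parts} is the definition of $D'f$, because $Z_1,\dots,Z_d$ annihilate functions of $\theta$. Both sides are continuous under bounded pointwise convergence of $a$, so the monotone class theorem gives the general case. Taking $f=1$ we see that $\sigma$ is admissible. Taking $f=\chi_E$ we find $\cD_\sigma E=(1-\sigma\cdot\nu_E)\mu_E$, which proves the last assertion.
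\end{proof}

\begin{Pro}\label{P:exist}
Every entire minimizer has a calibration.
\end{Pro}

\begin{proof}
Let $U\subset M$ be open and bounded. Choose $\eta\in C_c^\infty(M)$ with $0\le\eta\le1$ and $\eta=1$ on $U$, and a bounded open set $\Om$ containing the support of $\eta$. Let $f_j$ approximate $\chi_E$ as in (P1), and put
\[
\delta_j=\inf\Big\{\int\eta\,|\Ne(f_j+\ph)|\ \Big|\ \ph\in C_c^\infty(U)\Big\}.
\]
This is the distance from $\Ne f_j$ to a linear subspace of the space $L^1$ with weight $\eta$. By the Hahn--Banach theorem there is $\sigma_j$, with $|\sigma_j|\le1$, such that
\[
\int\eta\,\sigma_j\cdot\Ne f_j=\delta_j,\qquad\int\sigma_j\cdot\Ne\ph=0\quad\text{for all }\ph\in C_c^\infty(U).
\]
We apply \eqref{lg} to $f=\eta(f_j+\ph)+(1-\eta)\chi_E$. Since $\ph\,\Ne\eta=0$, this gives
\[
\int\eta\,d\mu_E\le\int\eta\,|\Ne(f_j+\ph)|+\int|f_j-\chi_E|\,|\Ne\eta| .
\]
Hence $\liminf\delta_j\ge\int\eta\,d\mu_E=\lim\int\eta|\Ne f_j|$. The non-negative functions $|\Ne f_j|-\sigma_j\cdot\Ne f_j$ therefore tend to $0$ in $L^1(U)$. For $\zeta\in C_c^\infty(U)$ it follows that
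\[
\int\zeta|\Ne f_j|+\int f_j\,\sigma_j\cdot\Ne\zeta=\int\zeta\big(|\Ne f_j|-\sigma_j\cdot\Ne f_j\big)\longrightarrow0 .
\]
Thus a weak$^*$ limit point $\sigma^U$ of the $\sigma_j$ satisfies $|\sigma^U|\le1$ and
\[
\int\sigma^U\cdot\Ne\zeta=0,\qquad\int\zeta\,d\mu_E+\int_E\sigma^U\cdot\Ne\zeta=0
\]
for all $\zeta\in C_c^\infty(U)$. We extend $\sigma^U$ by zero, let $U$ exhaust $M$, and take a second weak$^*$ limit.
\end{proof}

Let $\rho=|x|$ on $\MM_d$, and $\rho=(|x|^2+\theta^2)^{1/2}$ on $\GG$. Fix a smooth function $\eta_0:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and set $\eta_R=\eta_0(\rho/R)$. In all three spaces $\{\rho\le2R\}$ has volume at most $CR^3$ for $R\ge1$. If $E$ is an entire minimizer, the identity $\cD_\sigma E(\eta_R)=0$ for a calibration $\sigma$ yields
\begin{equation}\label{growth}
\mu_E(\{\rho\le R\})\le\int|\Ne\eta_R|\le CR^2,\qquad R\ge1 .
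\end{equation}
This is where the restriction $d\le3$ enters.

\section{\textbf{Some examples}}\label{S:examples}

\begin{Example}\label{E:planes}
Let $E=\{\ip{x}{\xi}>c\}$, with $|\xi|=1$. Then $D\chi_E$ is $(A\xi,0)$ times the product measure of $\p E$. Hence $\nu_E=(A\xi/|A\xi|,0)$, where we give the quotient the value $0$ on the null set $\{A\xi=0\}$. By Lemmas \ref{L:point} and \ref{L:defect}, $E$ is an entire minimizer.
\end{Example}

\begin{Example}\label{E:corr}
In $\GG$, let $E=\{\ip{x}{\xi}+h(\theta)>0\}$, with $|\xi|=1$ and $h$ Lipschitz. If $\lambda$ denotes arc-length along the lines $\p E\cap\{\theta=\text{const}\}$, the divergence theorem gives
\begin{equation}\label{normal}
D\chi_E=\big(A(\theta)\xi,\,h'(\theta)\big)\,d\lambda\,d\theta\qquad\text{on }\p E .
\end{equation}
The set \eqref{H} with $k>0$ corresponds to $h'=(b/k)|A\xi|$. Its normal is $\nu_E=(kA\xi/|A\xi|,b)$, so it is an entire minimizer. For $k=0$ the set \eqref{H} has the form $\{\pm\theta>c'\}$ and $\nu_E=(0,\pm1)$, with the same conclusion.

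Suppose that $\e=0$ and $kb\neq0$. Then $h'=(b/k)|\ip{\xi}{n}|$ is Lipschitz but not differentiable. The characteristic locus of $\p E$ consists of the lines on which $\ip{\xi}{n}=0$. Between two consecutive such lines, $\p E$ is ruled by the integral curves of one of the fields $bX\pm kY$. These project onto half-circles of radius $|b|/k$ in $\R^2$.
\end{Example}

\begin{Example}\label{E:helicoid}
Let $\e=0$. On $SE(2)$ we use the volume-preserving coordinates $(s,w,\theta)$, where $s=\ip{x}{n}$ and $w=\ip{x}{n^\perp}$. They satisfy
\[
Xs=1,\qquad Xw=0,\qquad Ys=w,\qquad Yw=-s .
\]
The right-handed helicoid is $\{w=0\}$. Let $\ph(s)=\eta_0(|s|/R)$. The flow of the compactly supported field $\ph(s)T$ carries the helicoid to the surfaces $\{w=t\ph(s)\}$, whose area over $\{|s|\le2R\}$ is
\[
\mathcal A(t)=2\pi\int_{-2R}^{2R}\sqrt{t^2\ph'^2+(s+t^2\ph\ph')^2}\ ds .
\]
Since $\ph'=0$ for $|s|\le R$, this function is smooth near $t=0$, and
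\[
\mathcal A''(0)=2\pi\int\Big(\frac{\ph'^2}{|s|}+2\,\mathrm{sgn}(s)\,\ph\ph'\Big)ds=2\pi\big(O(R^{-2})-2\big).
\]
For large $R$ this is negative, so the helicoid is unstable.
\end{Example}

\section{\textbf{Cutting off a translation}}\label{S:cutoff}

When $\e=0$, a diffeomorphism which does not preserve the horizontal distribution may destroy the finiteness of the perimeter. We therefore cut off translations by flows which preserve it. In this section $v\in\R^d$ is fixed, $E+v=\{(x+v,\theta)\mid(x,\theta)\in E\}$, and constants may depend on $v$ and $\e$.

We say that a diffeomorphism $\Phi$ of $M$ has \emph{distortion} $L$, a smooth field of $\ell\times\ell$ matrices, if
\begin{equation}\label{dist}
D(f\circ\Phi^{-1})=\Phi_\#(L\,Df)\qquad\text{for all }f\in BV_{loc}.
\end{equation}
In that case $\mu_{\Phi(E)}=\Phi_\#(|L\nu_E|\,\mu_E)$. If $\Phi'$ has distortion $L'$, then $\Phi'\circ\Phi$ has distortion $(L'\circ\Phi)L$.

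\begin{Lem}\label{L:flow}
There are constants $R_0\ge\max\{1,2|v|\}$ and $C$ with the following property. For $R\ge R_0$ and $|t|\le1$ there is a diffeomorphism $\Phi^R_t$ of $M$, with distortion $L^R_t$, such that:
\begin{enumerate}
\item on $\{\rho\le R/2\}$, $\Phi_t^R$ is the translation by $tv$ and $L^R_t=I$;
\item on $\{\rho\ge2R\}$, $\Phi^R_t$ is the identity and $L^R_t=I$;
\item at every point, and for every unit vector $\nu\in\R^\ell$,
\[
|L^R_t\nu|+|L^R_{-t}\nu|-2\le Ct^2R^{-2}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Write $\eta=\eta_R$ and $\p_v=v\cdot\nabla_x$. On $\MM_d$ let $V$ be the tangent field $v-\ip{v}{n}n$ of the sphere, and on $\GG$ let $q=\ip{v}{n^\perp}$. Define
\[
W=\begin{cases}\eta\,\p_v+(X\eta)\,V&\text{on }\MM_d,\\[2pt]
\eta\,\p_v+q\,(X\eta)\,Y-q\,(Y\eta)\,X&\text{on }\GG .\end{cases}
\]
This field is smooth and compactly supported. Let $\Phi_t=\Phi^R_t$ be its flow.

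We first check that $W$ preserves the distribution $\mathcal H$ spanned by $X$ and the tangent spaces of $\Theta$. On $\MM_d$ the function $\eta$ depends only on $x$, so the bracket of $W$ with a vector field of $\Theta$ is tangent to $\Theta$. Moreover,
\[
[W,X]=-(X\eta)\ip{v}{n}\,X-(X^2\eta)\,V .
\]
On $\GG$, put $\psi=\eta q$. Since $Yq=-\ip{v}{n}$, we have $W=\psi T-(Y\psi)X+(X\psi)Y$, which is the usual form of a contact field. Modulo $\mathcal H$,
\[
[W,X]\equiv-(X\psi)T+(X\psi)[Y,X]=0,\qquad[W,Y]\equiv-(Y\psi)T-(Y\psi)[X,Y]=0 .
\]

Let $\mathcal S$ be the class of finite sums of terms $g(\theta)\,\p^\alpha\eta$ with $|\alpha|\ge1$, where $g$ is smooth, independent of $R$, and $2\pi$-periodic in the case of $\GG$. The field $W-\eta\p_v$ has coefficients in $\mathcal S$, and $\p_v$ commutes with every $Z_i$. Hence $\operatorname{div}W\in\mathcal S$, and the brackets $[W,Z_i]$ have coefficients in $\mathcal S$. The $Z_j$ span the whole tangent bundle if $\e>0$, and they span $\mathcal H$ if $\e=0$. In both cases we can therefore write
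\[
[W,Z_i]=\sum_jb_{ij}Z_j,\qquad b_{ij}\in\mathcal S .
\]
Put $B=(b_{ij})+(\operatorname{div}W)I$. It vanishes outside $\{R<\rho<2R\}$. Since $|\p^\alpha\eta|\le C_\alpha R^{-|\alpha|}$, we have
\begin{equation}\label{Bbound}
|B|\le CR^{-1},\qquad|WB|\le CR^{-2}.
\end{equation}
For the second bound, note that $\p_v$ annihilates the factors $g(\theta)$ and so raises the order of each derivative of $\eta$. The remaining part $W-\eta\p_v$ has size $O(R^{-1})$, as do the first derivatives of $B$.

Define $L_t=L^R_t$ at each point by the linear equation
\[
\dot L_t=(B\circ\Phi_t)L_t,\qquad L_0=I .
\]
Let $f$ be smooth, let $f_t=f\circ\Phi_t^{-1}$, and let $J_t$ be the Jacobian of $\Phi_t$. From $\p_tf_t=-Wf_t$ we get
\[
\frac{d}{dt}\big((Z_if_t)\circ\Phi_t\big)=([W,Z_i]f_t)\circ\Phi_t ,
\]
while $\dot J_t=((\operatorname{div}W)\circ\Phi_t)J_t$. Thus $J_t\,(\Ne f_t)\circ\Phi_t$ and $L_t\Ne f$ solve the same linear equation with the same initial value, and so they agree. By the change of variables formula, this is \eqref{dist} for smooth $f$. Both sides of \eqref{dist}, as distributions, depend continuously on $f\in L^1_{loc}$. Hence $L_t$ is a distortion of $\Phi_t$.

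Properties (1) and (2) are clear, because $W=\p_v$ on $\{\rho\le R\}$ and $|v|\le R/2$. By \eqref{Bbound}, for $|t|\le1$ we have $|\dot L_t|\le CR^{-1}$ and
\[
|\ddot L_t|=\big|\big((WB+B^2)\circ\Phi_t\big)L_t\big|\le CR^{-2}.
\]
If $R_0$ is large, then $|L_t\nu|\ge1/2$, and so
\[
\frac{d^2}{dt^2}|L_t\nu|\le\frac{|\dot L_t\nu|^2}{|L_t\nu|}+|\ddot L_t\nu|\le CR^{-2}.
\]
This implies (3).
\end{proof}

In view of \eqref{growth}, the cost of one such cut-off is at most $Ct^2$ at every scale. We now spread the translation over many scales.

\begin{Pro}\label{P:key}
If $\sigma$ calibrates $E$, then $\sigma$ calibrates $E+v$ for every $v\in\R^d$.
\end{Pro}

\begin{proof}
Fix $R\ge R_0$ and $N\in\mathbb N$, and let $R_j=4^jR$. Define
\[
\Psi^\pm=\Phi^{R_N}_{\pm1/N}\circ\dots\circ\Phi^{R_1}_{\pm1/N},\qquad E^\pm=\Psi^\pm(E).
\]
Since $R+|v|\le R_1/2$, the map $\Psi^\pm$ is the translation by $\pm v$ on $\{\rho\le R\}$. It is the identity on $\{\rho\ge2R_N\}$.

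Write $L_j^\pm=L^{R_j}_{\pm1/N}$. The first $j-1$ factors of $\Psi^\pm$ fix $\{\rho\ge R_j/2\}$ pointwise, because $2R_{j-1}=R_j/2$. They therefore preserve $\{\rho<R_j/2\}$, where $L_j^\pm=I$. So $L_j^\pm$ is unchanged by composition with these factors, and $\Psi^\pm$ has distortion $L^\pm=L_N^\pm\cdots L_1^\pm$. The annuli $\{R_j/2<\rho<2R_j\}$ are disjoint, hence at each point at most one factor of $L^\pm$ differs from $I$.

Let $\Om=\{\rho<3R_N\}$. The set $E$ is an entire minimizer by Lemma \ref{L:defect}. From \eqref{excess}, Lemma \ref{L:flow} and \eqref{growth} we obtain
\begin{align*}
\cD_\sigma E^+(M)+\cD_\sigma E^-(M)&=P(E^+;\Om)+P(E^-;\Om)-2P(E;\Om)\\
&=\sum_{j=1}^N\int\big(|L_j^+\nu_E|+|L_j^-\nu_E|-2\big)\,d\mu_E\\
&\le\sum_{j=1}^N\frac{C}{N^2R_j^2}\ \mu_E(\{\rho\le2R_j\})\ \le\ \frac{C'}{N}.
\end{align*}
Both defects are non-negative measures, and $E^+$ coincides with $E+v$ in the open set $U=\{\rho<R\}+v$. Therefore $\cD_\sigma(E+v)(U)\le C'/N$. We let $N\to\infty$, and then $R\to\infty$.
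\end{proof}

\section{\textbf{The normal of a minimizer depends only on the orientation}}\label{S:A}

\begin{proof}[Proof of Theorem \ref{A}]
If \eqref{rep} holds, then $E$ is an entire minimizer by Lemmas \ref{L:point} and \ref{L:defect}.

Conversely, let $E$ be an entire minimizer and let $\mathcal K$ be the set of its calibrations. This set is convex and weak$^*$ compact, and it is non-empty by Proposition \ref{P:exist}. Take $\sigma^0\in\mathcal K$. By Proposition \ref{P:key}, $\sigma^0$ calibrates $E+v$ for every $v$. Equivalently, the translated field $\sigma^0(x+v,\theta)$ belongs to $\mathcal K$. By Fubini's theorem, so do the averages
\[
\sigma_r(x,\theta)=\frac1{|B_r|}\int_{B_r}\sigma^0(x+v,\theta)\,dv,\qquad B_r=\{v\in\R^d\mid|v|<r\}.
\]
For fixed $v$ we have $|\sigma_r(x+v,\theta)-\sigma_r(x,\theta)|\le C|v|/r$. A weak$^*$ limit point $\sigma\in\mathcal K$, as $r\to\infty$, is thus invariant under all translations in $x$. We write it as $\sigma=(a(\theta),b(\theta))$, with $a$ Borel and $|a|\le1$ everywhere.

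Suppose that $M=\MM_d$. Every $\zeta\in C_c^\infty(\R^d)$ is then a test function on $M$, with $\nabla_\Theta\zeta=0$. From $\cD_\sigma E(\zeta)=0$ and \eqref{parts} we get
\[
\int\zeta\,d\mu_E=-\int_Ea\cdot A\nabla_x\zeta=\int\zeta\,(a,0)\cdot\nu_E\,d\mu_E .
\]
Since $|a|\le1=|\nu_E|$, it follows that $\nu_E=(a,0)$ holds $\mu_E$-a.e.

Suppose that $M=\GG$. We test the admissibility of $\sigma$ with $\zeta=\ph(x)g(\theta)$, where $\int\ph\,dx=1$. This gives $\int bg'\,d\theta=0$ for all $g\in C_c^\infty(\R)$, so $b$ is constant. After changing $a$ on a null set we have $|a|^2+b^2\le1$ everywhere, and \eqref{rep} follows from Lemma \ref{L:point}.
\end{proof}

\section{\textbf{Classification of entire minimizers}}\label{S:BC}

For $E\subset M$ let $E_\theta=\{x\in\R^d\mid(x,\theta)\in E\}$.

\begin{Lem}\label{L:half}
Suppose that $E$ is non-trivial and satisfies \eqref{rep}, and that almost every section $E_\theta$ is a translate of a fixed set $F\subset\R^d$. Then $F$ is a half-space.
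\end{Lem}

\begin{proof}
Choose a Borel function $s:\Theta\to\{\pm1\}$ such that $s\ip{a}{n}\ge0$. Let $\ph\in C_c^\infty(\R^d)$ and $g\in C_c^\infty(\Theta)$ be non-negative. We apply \eqref{parts} to the field $s\,n$, recalling that $An=n$:
\[
-\int_\Theta g\,s\int_{E_\theta}n\cdot\nabla\ph\ dx\,d\theta=\int g\,\ph\,s\ip{a}{n}\,d\mu_E\ge0 .
\]
Letting $\ph$ run through a suitable countable dense family, we conclude that $s(\theta)\,\p_{n(\theta)}\chi_{E_\theta}\ge0$ in the sense of distributions for a.e.\ $\theta$. The same then holds with $F$ in place of $E_\theta$.

Consider the closed convex cone $K=\{v\in\R^d\mid\p_v\chi_F\ge0\}$. The closed set $K\cup(-K)$ contains almost every unit vector, so it equals $\R^d$. Since $\chi_F$ is not constant, $K\ne\R^d$. Thus $K\subset\{\ip{v}{\xi}\ge0\}$ for some unit vector $\xi$. A vector with $\ip{v}{\xi}>0$ does not lie in $-K$, so it lies in $K$. Hence $K=\{\ip{v}{\xi}\ge0\}$. This means that $\chi_F$ is a non-decreasing function of $\ip{x}{\xi}$ alone.
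\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The sets in the statement are minimizers by Example \ref{E:planes}. If $E$ is a non-trivial entire minimizer, Theorem \ref{A} gives $D''\chi_E=0$. As $\Sp^{d-1}$ is connected, $E=F\times\Sp^{d-1}$ for some $F\subset\R^d$. By Lemma \ref{L:half}, $F$ is a half-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The sets \eqref{H} are minimizers by Example \ref{E:corr}. Let $E$ be a non-trivial entire minimizer, let $a,b$ be as in Theorem \ref{A}, and put $k=\sqrt{1-b^2}$. Since $\nu_E$ is a unit vector, $|a|=k$ holds $\mu_E$-a.e.

\smallskip
\emph{Case 1: $k>0$.} We have $a\cdot D'\chi_E=k^2\mu_E$ and $D''\chi_E=b\,\mu_E$. Define a Lipschitz curve in $\R^2$ by
\[
\gamma(\theta)=\frac b{k^2}\int_0^\theta A(s)a(s)\,ds .
\]
By \eqref{parts}, the identity $D''\chi_E=(b/k^2)\,a\cdot D'\chi_E$ becomes the transport equation
\[
\int_E\big(\p_\theta\zeta-\gamma'(\theta)\cdot\nabla_x\zeta\big)=0,\qquad\zeta\in C_c^\infty(\GG).
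\]
Let $f$ be a mollification of $\chi_E$ in the variable $x$ only. Then $\p_\theta f=\gamma'\cdot\nabla_xf$, so $f$ and $\nabla_xf$ are Lipschitz, and the chain rule shows that $f(x-\gamma(\theta),\theta)$ is independent of $\theta$. Removing the mollification, we find a set $F$ such that $E_\theta=F-\gamma(\theta)$ for a.e.\ $\theta$.

By Lemma \ref{L:half}, $F$ is a half-plane. Hence $E=\{\ip{x}{\xi}+h(\theta)>0\}$ with $|\xi|=1$ and $h$ Lipschitz. Since $A(\theta)\xi\ne0$ for a.e.\ $\theta$, comparing \eqref{normal} with \eqref{rep} gives
\[
\frac{h'}{\sqrt{|A\xi|^2+h'^2}}=b\qquad\text{for a.e. }\theta .
\]
Therefore $h'=(b/k)|A\xi|$, and $E$ has the form \eqref{H}.

\smallskip
\emph{Case 2: $k=0$.} Replacing $E$ by its complement if necessary, we may assume that $b=1$. Then $X\chi_E=0$ and $\p_\theta\chi_E\ge0$. So there is a set $I\subset\R$ of full measure such that, up to null sets, $E_\theta$ is a union of lines parallel to $n(\theta)$ for $\theta\in I$, and $E_\theta\subset E_{\theta'}$ for $\theta<\theta'$ in $I$.

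Let $\theta_0=\inf\{\theta\in I\mid|E_\theta|>0\}$, and let $\theta'\in I$ with $\theta'>\theta_0$. Choose $\theta\in I\cap(\theta_0,\theta')$ such that $\theta'-\theta\notin\pi\mathbb Z$. Then $|E_\theta|>0$. The sets $E_\theta$ and $\R^2\setminus E_{\theta'}$ are unions of lines in two transverse directions, and their intersection is null. By Fubini's theorem, $\R^2\setminus E_{\theta'}$ is null. Hence $E=\{\theta>\theta_0\}$, and $\theta_0$ is finite because $E$ is non-trivial. As $S_\xi$ is strictly increasing, this is \eqref{H} with $k=0$.
\end{proof}

\section{\textbf{Classification of entire stationary graphs}}\label{S:D}

\begin{proof}[Proof of Theorem \ref{D}]
We write $x=(x_1,y)$ and regard functions of $(y,\theta)$ as functions on $\GG$. The vector $G=\Ne(x_1-u)$ depends only on $(y,\theta)$, and the integrand in \eqref{area} is $|G|$.

If $u$ is given by the formula in the statement, then $G\ne0$ a.e., and $G/|G|=(a(\theta),b)$ with $b$ constant. Hence $\int_{\R^2}(G/|G|)\cdot\Ne\ph\,dy\,d\theta=0$ for all $\ph\in C_c^\infty(\R^2)$, and $u$ is stationary.

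Conversely, let $u$ be stationary. By convexity, $\int_U|G|\le\int_U|G+\Ne\ph|$ for every bounded open $U\subset\R^2$ and every $\ph\in C_c^\infty(U)$. We apply the Hahn--Banach theorem in $L^1(U)$ and take a weak$^*$ limit as $U$ exhausts $\R^2$. This gives a field $\sigma(y,\theta)$ such that
\begin{equation}\label{graphcal}
|\sigma|\le1,\qquad\sigma\cdot G=|G|\ \text{ a.e.},\qquad\int_{\R^2}\sigma\cdot\Ne\ph\ dy\,d\theta=0 .
\end{equation}
The last identity holds for $\ph\in C_c^\infty(\R^2)$, and by density for all compactly supported $\ph\in W^{1,1}(\R^2)$. Given $\zeta\in C_c^\infty(\GG)$, the choice $\ph=\int_\R\zeta\,dx_1$ shows that $\sigma$ is admissible on $\GG$.

Let $E=\{x_1>u(y,\theta)\}$, and now take $\ph=\int_u^\infty\zeta\,dx_1$. By the chain rule,
\[
\int_u^\infty\Ne\zeta\ dx_1=\Ne\ph-\zeta(u,y,\theta)\,G .
\]
Integrating over $\R^2$, we see that $E$ has locally finite perimeter, and that $D\chi_E$ is the push-forward of $G\,dy\,d\theta$ to the graph of $u$. Taking the scalar product with $\sigma$ before integrating, we obtain from \eqref{graphcal}
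\[
\int_E\sigma\cdot\Ne\zeta=-\int_{\R^2}\zeta(u,y,\theta)\,|G|\,dy\,d\theta=-\int\zeta\,d\mu_E .
\]
Thus $\sigma$ calibrates $E$, and $E$ is a non-trivial entire minimizer. By Theorem \ref{C} it has the form \eqref{H}. Since $E$ is the epigraph of a finite function, $k>0$ and $\xi_1>0$. Solving the equation of its boundary for $x_1$ gives the stated formula, with $\alpha=-\xi_2/\xi_1$ and $\beta=-b/k$.
\end{proof}

\end{document}
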